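\documentclass[11pt]{article}
\usepackage[margin=28mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Hy}{\mathbb H}
\newcommand{\Sp}{\mathbb S}
\newcommand{\LL}{\mathcal L}
\newcommand{\HH}{\mathcal H}
\newcommand{\1}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Ree}{\operatorname{Re}}
\begin{document}

{\Large\bfseries An essential spectral gap for hyperbolic cone manifolds\\ of every dimension}

\medskip
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
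{\bf Abstract.} We prove that the geodesic flow of every closed hyperbolic cone manifold is ergodic, and that its correlations are given by finitely many exponential terms up to an error $O(e^{-(1/2-\eps)t})$. There is no restriction on the dimension, the cone angles or the singular locus. We give applications to billiards in hyperbolic polyhedra and to the counting of orthogeodesics.

\tableofcontents

\section{Introduction}

The dilogarithm identities of Bridgeman \cite{Br} and Luo--Tan \cite{LT} come from partitions of the unit tangent bundle of a hyperbolic surface. Such a partition gives an identity only if the geodesics it misses have measure zero, and this is usually deduced from ergodicity. Basmajian, Doan, Parlier and Tan \cite{BDPT}, building on \cite{BPT}, extended Bridgeman's identity to cone surfaces. They point out that no general ergodicity theorem was available for cone angles other than $2\pi/k$. They prove a weaker statement that suffices for their identity, and for cusped surfaces they use the identity to bound the number of prime orthogeodesics from above.

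For orbifolds one knows far more than ergodicity. Representation theory gives asymptotic expansions of correlations \cite{Ra,DFG}, and spectral theory counts geodesic arcs with explicit error terms \cite{Hu,LP}. See \cite{PP} for common perpendiculars. These methods need a lattice. The holonomy group of a cone manifold is in general not discrete, and the geodesic flow is discontinuous: a beam of geodesics that meets the singular locus is cut in two.

The dynamical approach to rates of mixing goes back to Dolgopyat \cite{Do} and Liverani \cite{Li}. For smooth contact Anosov flows, Tsujii \cite{Ts} obtained an explicit half-plane with finitely many resonances, using spaces that do not tolerate discontinuities. The closest work with discontinuities is that of Baladi and Liverani \cite{BL}. They prove exponential mixing, at an unspecified rate, for piecewise hyperbolic contact flows with three-dimensional phase space, assuming ergodicity, transversality and subexponential complexity of the singularities. Planar Sinai billiard flows are treated in \cite{BDL}. In higher dimensions the complexity of the singularities is a known obstacle. It is a hypothesis in \cite{BT}, and \cite{S3} is recent work on the collision map of three-dimensional dispersing billiards. For hyperbolicity of billiards in hyperbolic polygons, see \cite{GSG}.

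In this paper we prove an analogue of Tsujii's theorem for all closed hyperbolic cone manifolds. We study a transfer operator on a tensor product of two Sobolev spaces on the sphere at infinity, of orders $-m$ and $m$, one for each endpoint of a geodesic. As in \cite{Ts}, we localize at the scale $|\tau|^{-1/2}$, where $\tau$ is the frequency along the flow. As in \cite{BG,BL}, the orders are small enough for characteristic functions to be multipliers.

There are three main difficulties. First, we need cutting along the singular locus to be bounded for every $m<1/2$, and $k$ successive cuts to cost only a power of $k$. Second, we must prove that the complexity is subexponential. Both use the fact that passing to one side of a face of codimension two is a linear condition in Pl\"ucker coordinates. Third, we must exclude resonances on the imaginary axis. We do this by showing that eigenfunctions have bounded variation and no jumps.

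\subsection{Main results}

\begin{definition}
A \emph{closed hyperbolic cone manifold} of dimension $n\ge2$ is a connected space $X$ obtained from finitely many compact geodesic $n$-simplices of $\Hy^n$ by gluing their facets in pairs by isometries. Its \emph{regular part} $X^\circ$ is the set of points near which $X$ is isometric to an open subset of $\Hy^n$. We write $T^1X$ for the unit tangent bundle of $X^\circ$.
\end{definition}

The geodesic flow $\phi_t$ is defined almost everywhere on $T^1X$ and preserves the Liouville measure. Let $C_b^\infty$ be the space of smooth functions on $T^1X$ with all derivatives bounded, and put
\[
C_{f_1,f_2}(t)=\int_{T^1X}f_1\cdot(f_2\circ\phi_t).
\]

\begin{theorem}\label{thm:main}
Let $X$ be a closed hyperbolic cone manifold of dimension $n\ge2$. Its geodesic flow is ergodic. For every $0<\beta<1/2$ there are finitely many complex numbers $s_j$, with $-\beta\le\Ree s_j<0$, such that for all $f_1,f_2\in C_b^\infty$ and $t\ge0$,
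\[
C_{f_1,f_2}(t)=\frac{\int f_1\int f_2}{\Vol(T^1X)}+\sum_jP_j(t)e^{s_jt}+O(e^{-\beta t}).
\]
The $P_j$ are polynomials of bounded degree. Their coefficients and the implied constant are at most $C\|f_1\|_{C^r}\|f_2\|_{C^r}$, where $C$ and $r$ depend only on $X$ and $\beta$. In particular, the flow is exponentially mixing.
\end{theorem}

\begin{remark}
\begin{enumerate}
\item For $n=2$ the constant $1/2$ cannot be increased. A smooth surface already has infinitely many resonances with real part $-1/2$ \cite{DFG}.
\item For smooth manifolds the corresponding constant is $(n-1)/2$. We do not know whether $1/2$ is optimal for cone manifolds when $n\ge3$.
\item We do not treat cusps or totally geodesic boundary, both of which are allowed in \cite{BDPT}.
\end{enumerate}
\end{remark}

The double of a polyhedron is a closed cone manifold, and the billiard flow is a factor of its geodesic flow. This gives the following.

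\begin{corollary}
Let $P\subset\Hy^n$ be a compact polyhedron with connected interior, convex or not. The billiard flow in $P$ is ergodic. The expansion of Theorem \ref{thm:main} holds for smooth observables supported over the interior of $P$.
\end{corollary}

For $p,q\in X$, let $N_{p,q}(L)$ be the number of geodesic arcs from $p$ to $q$ of length at most $L$ whose interiors lie in $X^\circ$. When $p$ and $q$ are cone points of a surface, these arcs are the orthogeodesics from $p$ to $q$. Let $\Theta_p$ be the total solid angle at $p$.

\begin{theorem}\label{thm:count}
Let $X$ be as above, $p,q\in X$ and $d=n-1$. For every $\eps>0$ there are finitely many $s_j$ with $-\frac1{2n}<\Ree s_j<0$, and polynomials $Q_j$, such that
\[
N_{p,q}(L)=\frac{\Theta_p\Theta_q}{d\,2^d\Vol(T^1X)}\,e^{dL}+\sum_jQ_j(L)e^{(d+s_j)L}+O\bigl(e^{(d-\frac1{2n}+\eps)L}\bigr).
\]
\end{theorem}

For a surface with cone angles $\theta_p,\theta_q$, the main term is $\theta_p\theta_qe^L/(4\pi\operatorname{area}X)$. The error exponent is then $3/4+\eps$, which is, up to $\eps$, Huber's exponent for smooth surfaces \cite{Hu}.

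\subsection{Organization}
Section \ref{sec:setup} describes the coding of geodesics and the Sobolev spaces. In Section \ref{sec:main} we deduce Theorem \ref{thm:main} from an estimate for the transfer operator and from weak mixing. The estimate is proved in Section \ref{sec:transfer}, and Theorem \ref{thm:count} in Section \ref{sec:count}. Section \ref{sec:cyl} proves the two facts about singularities on which these rest. Weak mixing is proved in Section \ref{sec:erg}.

\section{Preliminaries and setup}\label{sec:setup}

\subsection{Notation}
Throughout, $d=n-1$, $0<m<1/2$, $s=\sigma+i\tau$ and $\langle\xi\rangle=1+|\xi|$. We use the ball model of $\Hy^n$, with centre $o$ and boundary sphere $\Sp$. A \emph{ridge} is a face of codimension two.

\begin{center}
\begin{tabular}{|l|c|c|}\hline
{\bf Object}&{\bf Section}&{\bf Notation}\\\hline
Space of chords and its measure&\ref{sec:coding}&$G,\ \lambda$\\
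Cylinder, holonomy and expansion of a word&\ref{sec:coding}&$D_w,\ g_w,\ \Lambda_w$\\
Linear form of a ridge&\ref{sec:coding}&$\varphi_R$\\
Tensor product Sobolev space and its dual&\ref{sec:sob}&$H,\ H^*$\\
Localized space and transfer operator&\ref{sec:main}&$\HH(h,\theta),\ \LL_s$\\\hline
\end{tabular}
\end{center}

\subsection{Coding of geodesics}\label{sec:coding}
After subdividing, we may assume that $X$ is a simplicial complex. Fix copies $\Delta_i\subset\Hy^n$ of its $n$-simplices.

\begin{lemma}\label{lem:cross}
A geodesic segment of length at most $\pi$ that meets no ridge crosses a bounded number of facets.
\end{lemma}
\begin{proof}
We argue by induction on the dimension, allowing spherical simplices as well. Dimension one is clear. The segment is a union of boundedly many short pieces, each contained in the open star of a vertex. Radial projection takes such a piece to a geodesic of length less than $\pi$ in the link, which crosses the same number of facets.
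\end{proof}

We write an oriented geodesic of $\Hy^n$ as $z=(x,y)\in\Sp\times\Sp$, with $y$ its forward endpoint. Let $G_i$ be the set of geodesics meeting the interior of $\Delta_i$, and let $G$ be the disjoint union of the $G_i$. The Euclidean distance $|x-y|$ is bounded below on $G$. The function
\[
t(p,y)=\log\frac{1-|p|^2}{|p-y|^2}
\]
increases at unit speed as $p$ moves towards $y$. In the coordinates $(x,y,t)$, Liouville measure is $d\lambda\,dt$, where $d\lambda=c_n|x-y|^{-2d}dx\,dy$. If $g$ is an isometry with conformal factor $g'$ on $\Sp$, then
\begin{equation}\label{eq:mob}
|gx-gy|^2=g'(x)g'(y)|x-y|^2,\qquad t(gp,gy)=t(p,y)-\log g'(y).
\end{equation}
We also use that the mixed Hessian $\partial_x\partial_y\log|x-y|$ is invertible off the diagonal. In stereographic coordinates it is a nonzero multiple of a reflection matrix.

A \emph{letter} $a$ is a simplex $\Delta_i$ together with one of its facets. If this facet is glued to $\Delta_j$, let $g_a$ be the gluing isometry, so that $g_a^{-1}\Delta_j$ is adjacent to $\Delta_i$. A sequence $w=a_1\cdots a_k$ of consecutive letters unfolds to a chain of $k+1$ simplices starting at $\Delta_i$. Put $g_w=g_{a_k}\cdots g_{a_1}$. The \emph{cylinder} $D_w\subset G_i$ is the open set of geodesics crossing the interiors of the $k$ unfolded facets, transversally and in the direction of the chain. We call $w$ a \emph{word} if $D_w\neq\emptyset$. The map $T$ equal to $g_a$ on $D_a$ is almost everywhere invertible on $G$ and preserves $\lambda$.

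Put $\Lambda_w=e^{\dist(o,g_wo)}$. By \eqref{eq:mob} and Lemma \ref{lem:cross}, there is $c>0$ such that for words of length $k$,
\begin{equation}\label{eq:hyp}
g_w'(y)\asymp\Lambda_w,\quad g_w'(x)\asymp\Lambda_w^{-1}\quad\text{on }\overline{D_w},\qquad \Lambda_w\ge ce^{ck}.
\end{equation}

In the hyperboloid model put $\hat x=(x,1)\in\R^{n,1}$ and $V=\bigwedge^2\R^{n,1}$. A ridge $R$ with vertices $v_1,\dots,v_{n-1}$ defines
\[
\varphi_R(z)=\det(\hat x,\hat y,v_1,\dots,v_{n-1}),
\]
which is a nonzero linear form in $\hat x\wedge\hat y\in V$. By Cramer's rule, $z$ crosses the interior of a facet in a given direction if and only if the forms of its $n$ ridges, suitably oriented, are positive at $z$. We record three consequences.
\begin{itemize}
\item[(P1)] For a word of length $k$, the set $D_w$ is defined by at most $nk$ inequalities $\varphi_R>0$.
\item[(P2)] Two exit facets of one simplex impose opposite inequalities for their common ridge.
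\item[(P3)] A geodesic in $\partial D_w$ meets all the closed facets of $w$, in order. For one of these facets, either the meeting point lies on a ridge, or the geodesic lies in the hyperplane of the facet. In the second case it meets a ridge in each direction from that point.
\end{itemize}

\subsection{Sobolev spaces}\label{sec:sob}
On $\R^d$ let $\dot H^{\pm m}$ have the norm $\||\xi|^{\pm m}\hat f\|_2$. Recall that $\|f\|^2_{\dot H^m}$ is a constant times $[f]^2_{\R^d}$, where
\[
[f]_K^2=\iint_{K\times K}\frac{|f(y)-f(y')|^2}{|y-y'|^{d+2m}}\,dy\,dy'.
\]
A \emph{unit cell} is the image of the unit cube under a bi-Lipschitz map with a fixed constant. Write $f_K$ for the mean of $f$ on $K$. We use the following standard facts, see \cite{Lieb} and \cite[Ch.~1, \S11]{LM}.
\begin{itemize}
\item[(S1)] The maps $f\mapsto(g')^{d/2\mp m}f\circ g$, for $g$ M\"obius, are uniformly bounded on $H^{\pm m}(\Sp)$. Stereographic projection with the same weight identifies $H^{\pm m}(\Sp)$ with $\dot H^{\pm m}(\R^d)$, up to equivalent norms.
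\item[(S2)] (Hardy) $\||y-a|^{-m}f\|_2\le C\|f\|_{\dot H^m}$ for every $a\in\R^d$.
\item[(S3)] $\|\1_K(f-f_K)\|_{\dot H^m}\le C[f]_K$ for every unit cell $K$. This uses $m<1/2$.
\item[(S4)] On functions supported in a ball of radius $r$, multiplication by $b$ has norm at most $C(\sup|b|+r\operatorname{Lip}b)$ on $\dot H^{\pm m}$.
\end{itemize}
By (S2) and (S3), the characteristic function of a rescaled unit cell is a uniformly bounded multiplier of $\dot H^{\pm m}$. For disjoint unit cells $K$ we also get
\begin{equation}\label{eq:split}
\sum_K\|\1_Kf\|^2_{\dot H^m}\le C\bigl(\|f\|_{\dot H^m}^2+\|f\|_2^2\bigr).
\end{equation}
The formula for $[f]$ shows that $\|\sum f_j\|^2_{\dot H^m}\le2\sum\|f_j\|^2_{\dot H^m}$ when the $f_j$ vanish outside disjoint sets.

\begin{lemma}\label{lem:merge}
Let $u_K$ be supported in disjoint unit cells $K$, and let $\mu_K=\int u_K$. Then $|\mu_K|\le C\|u_K\|_{\dot H^{-m}}$, and for every $a\in\R^d$,
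\[
\Bigl\|\sum u_K\Bigr\|^2_{\dot H^{-m}}\le C\sum\|u_K\|^2_{\dot H^{-m}}+C\sum\langle\dist(a,K)\rangle^{2m}|\mu_K|^2 .
\]
\end{lemma}
\begin{proof}
The first claim holds because $\|\1_K\|_{\dot H^m}\le C$. For $f\in\dot H^m$ write
\[
\int u_Kf=\int u_K\1_K(f-f_K)+\mu_Kf_K .
\]
Sum over $K$ and apply Cauchy--Schwarz. The first terms are controlled by (S3). For the second terms, (S2) gives $\sum\langle\dist(a,K)\rangle^{-2m}|f_K|^2\le C\|f\|^2_{\dot H^m}$.
\end{proof}

Our basic spaces are the Hilbert tensor products
\[
H=H^{-m}(\Sp_x)\otimes H^m(\Sp_y),\qquad H^*=H^m(\Sp_x)\otimes H^{-m}(\Sp_y).
\]
Any of the above inequalities may be applied in one of the two variables.

\subsection{Two properties of cylinders}
The following statements are proved in Section \ref{sec:cyl}. Put $D=\dim V$.

\begin{proposition}\label{prop:mult}
For every word $w$ of length $k$, multiplication by $\1_{D_w}$ has norm at most $Ck^D$ on $H$ and on $H^*$. The same holds for $\1_{g_wD_w}$.
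\end{proposition}

\begin{proposition}\label{prop:complex}
For every $\eps>0$ there is $C$ with the following property. For each $k$ there is $\eta>0$ such that every ball of radius $\eta$ in $\Sp\times\Sp$ meets at most $Ce^{\eps k}$ of the sets $D_w$, and at most $Ce^{\eps k}$ of the sets $g_wD_w$, with $w$ of length $k$.
\end{proposition}

\section{Proof of the main theorem}\label{sec:main}

Define the transfer operator on functions on $G$ by
\[
(\LL_su)(g_az)=g_a'(y)^{-s}u(z),\qquad z=(x,y)\in D_a .
\]
For small $h$, partition $\Sp$ into \emph{cells} of diameter $\asymp h$ by projecting a cubical grid from the boundary of a cube. Let $x_I$ be the centre of the cell $I$. A \emph{box} is a product $B=I\times J$ of cells that meets some $G_i$, counted once for each such $i$. For $\theta\in\R$ and functions on the disjoint union of the boxes, set
\[
\|u\|^2=\sum_B\bigl\|\1_B|y-x_I|^{2i\theta}u\bigr\|_H^2,\qquad
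\|E\|_*^2=\sum_B\bigl\|\1_B|y-x_I|^{-2i\theta}E\bigr\|_{H^*}^2 .
\]
Let $\HH(h,\theta)$ be the completion of the bounded functions of finite norm. The density of $\lambda$ is smooth near $\overline G$, so $|\int uE\,d\lambda|\le C\|u\|\,\|E\|_*$.

Theorem \ref{thm:main} rests on the next two propositions, proved in Sections \ref{sec:transfer} and \ref{sec:erg}.

\begin{proposition}\label{prop:transfer}
Let $0<\beta_0<m$. There are $k,\tau_0,h_0$ such that the following hold for $-\beta_0\le\sigma\le2$.
\begin{enumerate}
\item If $|\tau|\ge\tau_0$, then $\|\LL_s\|\le C$ and $\|\LL_s^k\|\le\frac12$ on $\HH(|\tau|^{-1/2},\tau)$.
\item For $|\tau|\le\tau_0+1$, the $\LL_s$ form a holomorphic family of bounded operators on $\HH(h_0,0)$. There is a compact operator $\mathcal K$ with $\|\LL_s^ku\|\le\frac12\|u\|+\|\mathcal Ku\|$. If $\sigma\ge1$, then $\|\LL_s^k\|\le\frac12$.
\end{enumerate}
\end{proposition}

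\begin{proposition}\label{prop:wm}
Every $u\in L^2(T^1X)$ with $u\circ\phi_t=e^{i\tau t}u$ for all $t$ is constant.
\end{proposition}

From now on, norms at the parameter $s$ are taken in the space given by Proposition \ref{prop:transfer}.

\begin{corollary}\label{cor:cont}
Let $F_s,E_s$ be functions on $G$, holomorphic in $s$, whose supremum norms and whose norms $\|F_s\|$, $\|E_s\|_*$ are locally bounded. Then
\[
Z(s)=\sum_{j\ge1}\int\LL_s^jF_s\cdot E_s\,d\lambda
\]
continues meromorphically from $1<\sigma<2$ to $-\beta_0<\sigma<2$. Given $\beta_1<\beta_0$, its poles in $-\beta_1\le\sigma\le3/2$ lie in a finite set and have bounded order, independently of $F,E$. In that strip, outside any fixed neighbourhood of this set, $|Z(s)|\le C\|F_s\|\,\|E_s\|_*$.
\end{corollary}
\begin{proof}
For $|\tau|>\tau_0$ each term is holomorphic, and the series converges geometrically by (1). For $|\tau|<\tau_0+1$, part (2) shows that $1-\LL_s^k$, and hence $1-\LL_s$, has finite-dimensional kernel and closed range. Since $1-\LL_s$ is invertible for $\sigma\ge1$, continuity of the index shows that it is Fredholm of index zero throughout. By the analytic Fredholm theorem, $\LL_s(1-\LL_s)^{-1}$ is meromorphic.
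\end{proof}

For $f_1,f_2\in L^2$ let $\widehat C_{f_1,f_2}(s)=\int_0^\infty e^{-st}C_{f_1,f_2}(t)\,dt$. This is holomorphic for $\sigma>0$. By the spectral theorem and Proposition \ref{prop:wm},
\begin{equation}\label{eq:atoms}
\lim_{\sigma\downarrow0}\sigma\,\widehat C_{f_1,f_2}(\sigma+i\tau)=
\begin{cases}\int f_1\int f_2\,/\Vol(T^1X),&\tau=0,\\0,&\tau\ne0.\end{cases}
\end{equation}
So if $\widehat C$ continues meromorphically across the imaginary axis, its only possible pole there is a simple pole at $0$, with the residue shown.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Ergodicity follows from Proposition \ref{prop:wm}. Choose $\beta<\beta_0<m<1/2$. Let $[t_-(z),t_+(z)]$ be the interval during which $z\in G_i$ lies in $\Delta_i$, and put
\[
F_s(z)=\int_{t_-}^{t_+}e^{st}f_1(z,t)\,dt,\qquad E_s(z)=\int_{t_-}^{t_+}e^{-st}f_2(z,t)\,dt .
\]
Split the integral defining $\widehat C_{f_1,f_2}$ according to the number of facets crossed. By \eqref{eq:mob}, we get $\widehat C_{f_1,f_2}=Z+Z_0$. Here $Z_0$, the term with no crossing, is entire and bounded on vertical strips.

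The sets $G_i$ and the functions $e^{t_\pm}$ are semialgebraic. Hence, in stereographic charts, $t_\pm$ have boundedly many intervals of monotonicity on each coordinate line. It follows that $F_s$ and $E_s$, extended by zero, are bounded and of bounded variation, uniformly in $\tau$. Bounded functions of bounded variation lie in $H^m(\Sp\times\Sp)$, which embeds in both $H$ and $H^*$. The number of boxes and the derivatives of $|y-x_I|^{2i\theta}$ are polynomial in $\tau$. Therefore
\[
\|F_s\|\,\|E_s\|_*\le C\langle\tau\rangle^A\|f_1\|_{C^1}\|f_2\|_{C^1}
\]
for some $A$, and Corollary \ref{cor:cont} applies.

Let $\mathcal X$ generate the flow, fix an integer $b\ge A+2$, and put $f_3=(1+\mathcal X)^bf_2$. Almost every orbit stays in $X^\circ$, so $(1+\partial_t)^bC_{f_1,f_2}=C_{f_1,f_3}$ and $\int f_3=\int f_2$. Solving this differential equation gives
\[
C_{f_1,f_2}(t)=O(\langle t\rangle^{b}e^{-t})+\frac1{2\pi i}\int_{\sigma=1}\frac{e^{st}\,\widehat C_{f_1,f_3}(s)}{(1+s)^b}\,ds .
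\]
Move the contour to a line $\sigma=-\beta_1$ that avoids the finite set of Corollary \ref{cor:cont}, with $\beta<\beta_1<\beta_0$. By \eqref{eq:atoms}, the only pole with $\sigma\ge0$ gives the main term. The other residues have the form $P_j(t)e^{s_jt}$, and those with $\Ree s_j<-\beta$ are absorbed in the error.
\end{proof}

\section{Estimating the transfer operator}\label{sec:transfer}

We treat the two cases of Proposition \ref{prop:transfer} together. In case 1 we have $\theta=\tau$ and $h^2|\theta|=1$. In case 2 we have $\theta=0$ and $\tau$ bounded. Fix $k$. We assume that $h$ is small in terms of $k$ and, in case 2, of the bound on $\tau$. All constants $C$ are then independent of $k$, $h$ and $s$.

Let $u\in\HH(h,\theta)$, and put $v_B=\1_B|y-x_I|^{2i\theta}u$ for $B=I\times J$.

\subsection{One branch}
Fix a word $w$ of length $k$, and write $g=g_w$, $\Lambda=\Lambda_w$. Fix also a source cell $J$ for the variable $y$ and a target cell $I'$ for the variable $x$. Consider the cells $I$ such that $I\times J$ contains a point of $D_w\cap(g^{-1}I'\times\Sp)$. By \eqref{eq:hyp}, they lie within $C\Lambda h$ of $a=g^{-1}x_{I'}$. Put
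\[
v_I=\1_{g^{-1}I'}(x)\,\1_{D_w}v_{I\times J},\qquad
\vartheta_I(y)=2\theta\log\frac{|y-a|}{|y-x_I|},\qquad
W=\sum_Ie^{i\vartheta_I}v_I .
\]
By \eqref{eq:mob}, we have $|gy-x_{I'}|^{2}=g'(a)g'(y)|y-a|^2$. Hence the contribution of $(w,J)$ to $\1_{I'}(x)|y-x_{I'}|^{2i\theta}\LL_s^ku$ is, up to a constant of modulus one,
\[
U=\bigl(g'(y)^{-s+i\theta}\,W\bigr)\circ g^{-1}.
\]
In case 1 the exponent $-s+i\theta$ is real. In case 2 it is bounded.

\begin{lemma}\label{lem:branch}
Summing over the target cells $J'$, we have
\[
\sum_{J'}\|\1_{J'}(y)U\|_H^2\le C\Lambda^{-2(\sigma+m)}\sum_I\|v_I\|_H^2+C\Lambda^{-2\sigma}\sum_I\kappa(v_I)^2 .
\]
In case 1, $\kappa=0$. In case 2, $\kappa$ is a seminorm on functions supported in $I\times J$ that is given by a compact operator and satisfies $\kappa\le C\|\cdot\|_H$.
\end{lemma}

\begin{proof}
By \eqref{eq:split}, rescaled, the left side is at most
\[
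C\|U\|_H^2+Ch^{-2m}\|U\|^2_{H^{-m}\otimes L^2}.
\]
Since $h$ is small, \eqref{eq:hyp} holds on the support of $W$, and (S4) lets us replace $g'(x)$ and $g'(y)$ by $\Lambda^{-1}$ and $\Lambda$. By (S1), composition with $g^{-1}$ multiplies norms by at most a constant times
\[
\Lambda^{-d/2-m}\ \text{ in }H^{-m}_x,\qquad\Lambda^{d/2-m}\ \text{ in }H^m_y,\qquad\Lambda^{d/2}\ \text{ in }L^2_y .
\]
Take stereographic coordinates centred near $a$ and near $J$, and dilate them by $1/h$. Call them $X$ and $Y$. The cells become unit cells. Let a tilde denote the Fourier transform in $Y$, with dual variable $\eta$. The left side is then at most $C\Lambda^{-2(\sigma+m)}h^{2d}\,\mathcal I$, where
\begin{equation}\label{eq:I}
\mathcal I=\int\Bigl(1+\frac{|\eta|}\Lambda\Bigr)^{2m}\|\widetilde W(\cdot,\eta)\|^2_{\dot H^{-m}}\,d\eta .
\end{equation}
As $v_I$ is supported in a unit cell in $Y$, (S2) gives
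\[
\|v_I\|_H^2\asymp h^{2d}\int\langle\eta\rangle^{2m}\|\tilde v_I(\cdot,\eta)\|^2_{\dot H^{-m}}\,d\eta .
\]
Let $X_I$ be the coordinate of $x_I$. There are at most $C\Lambda$ units between any two of these points.

\emph{Case 1.} Let $b_I$ be the $Y$-gradient of $\vartheta_I$ at the centre of $J$. The mixed Hessian of $\log|x-y|$ is invertible and $h^2|\theta|=1$, so
\[
|b_I|\le C\Lambda,\qquad|b_I-b_{I_0}|\asymp|X_I-X_{I_0}|
\]
for any two cells $I,I_0$ in the sum. The second $Y$-derivatives of $\vartheta_I$ are $O(\Lambda h)$. By (S4), we may absorb $e^{i(\vartheta_I-b_I\cdot Y)}$ into $v_I$. Then
\[
\widetilde W(\cdot,\eta)=\sum_I\tilde v_I(\cdot,\eta-b_I).
\]
Given $\eta$, choose $I_0$ to minimize $|\eta-b_{I_0}|$. Then $|b_I-b_{I_0}|\le2|\eta-b_I|$, so
\[
\langle X_I-X_{I_0}\rangle\le C\min\bigl(\Lambda,\langle\eta-b_I\rangle\bigr).
\]
Also $1+|\eta|/\Lambda\le C(1+|\eta-b_I|/\Lambda)$. Multiplying these two bounds,
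\[
\Bigl(1+\frac{|\eta|}\Lambda\Bigr)\langle X_I-X_{I_0}\rangle\le C\langle\eta-b_I\rangle .
\]
Lemma \ref{lem:merge}, centred at $X_{I_0}$, now bounds the integrand of \eqref{eq:I} by
\[
C\sum_I\langle\eta-b_I\rangle^{2m}\|\tilde v_I(\cdot,\eta-b_I)\|^2_{\dot H^{-m}} .
\]
Integrating in $\eta$ gives $h^{2d}\mathcal I\le C\sum\|v_I\|_H^2$.

\emph{Case 2.} Here $\vartheta_I=0$. For any $I_0$ we have $(1+|\eta|/\Lambda)\langle X_I-X_{I_0}\rangle\le C(\Lambda+|\eta|)$. Lemma \ref{lem:merge} gives
\[
h^{2d}\mathcal I\le C\sum_I\|v_I\|_H^2+C\Lambda^{2m}\sum_I\kappa(v_I)^2,\qquad
\kappa(v)=h^d\Bigl\|\int v\,dX\Bigr\|_{L^2(dY)} .
\]
The map $v\mapsto\int v\,dX$ is bounded into the functions in $H^m$ supported in $J$. By Rellich's theorem it is compact into $L^2$.
\end{proof}

\subsection{Summing over the branches}
\begin{proof}[Proof of Proposition \ref{prop:transfer}]
By Proposition \ref{prop:complex}, a target box receives contributions from at most $Ce^{\eps k}$ words. For each word it receives contributions from boundedly many $J$, by \eqref{eq:hyp}. Likewise, a source box meets at most $Ce^{\eps k}$ cylinders, and for each of them it contributes to boundedly many $I'$. By (S1) and Proposition \ref{prop:mult}, $\|v_I\|_H\le Ck^D\|v_{I\times J}\|_H$. Lemma \ref{lem:branch} and Cauchy--Schwarz therefore give
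\[
\|\LL_s^ku\|\le Ck^De^{\eps k}\max_w\Lambda_w^{-(\sigma+m)}\,\|u\|+\|\mathcal Ku\|.
\]
In case 1, $\mathcal K=0$. In case 2, $\mathcal K$ is compact, and since $\kappa\le C\|\cdot\|_H$ we also have $\|\LL_s^k\|\le Ck^De^{\eps k}\max_w\Lambda_w^{-\sigma}$.

We have $\sigma+m\ge m-\beta_0>0$ and $\Lambda_w\ge ce^{ck}$. Choose $\eps$ small and then $k$ large, so that the first coefficient is at most $1/2$, and so is the second when $\sigma\ge1$. Next choose $\tau_0$ so that $\tau_0^{-1/2}$ is small enough for words of length $1$ and $k$. Finally choose $h_0$. The estimate for words of length $1$ bounds $\LL_s$. On $\HH(h_0,0)$ the parameter $s$ enters only through the multipliers $g_a'(y)^{-s}$, so the dependence on $s$ is holomorphic.
\end{proof}

\section{Counting orthogeodesics}\label{sec:count}

We begin with a bound for the number of overlapping unfoldings.

\begin{lemma}\label{lem:tube}
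Fix $r,\eps>0$. For every $b\in\Hy^n$, at most $Ce^{\eps\dist(o,b)}$ words have their last unfolded simplex within distance $r$ of $b$. Hence at most $Ce^{(d+\eps)t}$ words end within distance $t$ of $o$.
\end{lemma}
\begin{proof}
Take $k$ and $\eta$ as in Proposition \ref{prop:complex}, for an exponent $\eps'$. The geodesics in question pass within a bounded distance of $o$ and of $b$. Divide them into $C(\eta)$ classes, so that two in the same class are very close near both points. By convexity they are also very close in between. Thus, for every initial subword $w'$, the map $g_{w'}$ sends the geodesics of one class in $D_{w'}$ into a ball of radius $\eta$. Within a class, each further block of $k$ letters can therefore be chosen in at most $Ce^{\eps'k}$ ways. By Lemma \ref{lem:cross} the words have length at most $C\dist(o,b)+C$. Take $\eps'$ small and $k$ large.
\end{proof}

Subdivide $X$ so that $p$ and $q$ are vertices. In this section we consider only words $w$ whose first facet is opposite a vertex $\hat p$ representing $p$, and whose last facet is opposite a vertex $\hat q$ of the last simplex representing $q$. Put $q_w=g_w^{-1}\hat q$ and $\ell_w=\dist(\hat p,q_w)$.

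For small $\delta>0$, let $R_w$ be the set of geodesics passing within distance $\operatorname{arsinh}\delta$ first of $\hat p$ and then of $q_w$. If $R_w$ meets $D_w$, then $\ell_w\ge c$ and $R_w$ is connected. Call $w$ \emph{good} if $R_w\subset D_w$. Call it \emph{bad} if $R_w$ meets $D_w$ and $w$ is not good.

Distinct good words give distinct arcs $[\hat p,q_w]$ from $p$ to $q$. Conversely, take a long arc from $p$ to $q$ with interior in $X^\circ$. Approximate it, between the stars of $p$ and $q$, by geodesics avoiding all ridges. Some word $w$ occurs for arbitrarily close approximations. This word is good or bad, and the arc is the image of $[\hat p,q_w]$. So, up to $O(1)$, $N_{p,q}(L)$ lies between the number of good words with $\ell_w\le L$ and the number of good or bad ones.

\begin{lemma}\label{lem:bad}
The number of bad words with $\ell_w\le L$ is $O\bigl(e^{\eps L}(\delta e^{dL}+e^{(d-1/2)L})\bigr)$.
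\end{lemma}
\begin{proof}
Consider the bad words with $\ell_w\in[\ell,\ell+1]$, for $\ell$ large. For each of them there is $z\in R_w\cap\partial D_w$. By (P3), $z$ meets a ridge $R$ of one of the facets at a point between $\hat p$ and $q_w$, at distance at least $c$ from both. (In the second case of (P3), move towards the middle of the segment.) By symmetry, assume that this point is at distance in $[t,t+1]$ from $\hat p$, for an integer $t\le\ell/2+1$.

By Lemma \ref{lem:tube}, there are $O(e^{(d+\eps)t})$ choices of $R$. The ray from $\hat p$ to the forward endpoint of $z$ passes within $C\delta e^{-t}$ of that point of $R$. So, seen from $\hat p$, the direction of $q_w$ is within $C\rho$ of the radial projection of the relevant part of $R$, where $\rho=\delta e^{-2t}+e^{-\ell}$. This projection is covered by $C(e^{-t}/\rho)^{d-1}$ balls of radius $\rho$, since $\dim R=d-1$. Hence $q_w$ lies in one of $Ce^{-(d-1)t}\rho\,e^{d\ell}$ unit balls of $\Hy^n$. Each ball accounts for $O(e^{\eps\ell})$ words, by Lemma \ref{lem:tube}. The total is at most
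\[
Ce^{2\eps\ell}\sum_{t\le\ell/2+1}e^{t}(\delta e^{-2t}+e^{-\ell})e^{d\ell}\le Ce^{2\eps\ell}\bigl(\delta e^{d\ell}+e^{(d-1/2)\ell}\bigr).
\]
Sum over $\ell$ and rename $\eps$.
\end{proof}

Let $\chi\ge0$ be a smooth radial function on $\R^d$ with integral one, supported in the unit ball. On a simplex with vertex $\hat p$, put
\[
A_p(z)=\delta^{-d}\chi\bigl(\delta^{-1}\sinh\dist(\hat p,z)\bigr)
\]
if $z$ exits through the facet opposite $\hat p$. Put $A_p=0$ everywhere else. Define $A_q$ in the same way, using geodesics that enter through the facet opposite $\hat q$. Set
\[
F_s=A_pe^{st(\hat p,y)},\qquad E_s=A_qe^{-st(\hat q,y)} .
\]

\begin{lemma}\label{lem:norm}
We have $\|F_s\|\,\|E_s\|_*\le C\delta^{-d}(1+\delta|\tau|)$.
\end{lemma}
\begin{proof}
By Proposition \ref{prop:mult} we may drop the conditions on exit and entry. The geodesics through $\hat p$ form the graph of a diffeomorphism of $\Sp$, and $F_s$ is supported within $C\delta$ of this graph. The $y$-gradient of $t(\hat p,y)+2\log|y-x|$ vanishes on the graph. This is clear for $\hat p=o$, and follows in general from \eqref{eq:mob}. So in case 1 the phase of $|y-x_I|^{2i\tau}F_s$ has $y$-gradient $O(|\tau|(h+\delta))$. In case 2 the gradient is bounded.

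Put $r=\min(h,\delta)$, and subdivide each cell $J$ into cells of size $r$. This cuts the functions on the boxes into $O(\delta^dr^{-2d})$ nonzero pieces, each supported in a set of diameter $O(r)$. Up to the characteristic function of a product of cells, each piece is bounded by $C\delta^{-d}$ and has $y$-Lipschitz constant at most $C\delta^{-d}(1+\delta|\tau|)/r$. By scaling, its norm in $H$ is at most $C\delta^{-d}r^d(1+\delta|\tau|)$. Pieces in one box have disjoint supports in $y$, so their squared norms add, up to a constant. Thus $\|F_s\|\le C\delta^{-d/2}(1+\delta|\tau|)$.

For $E_s$, subdivide in $x$ instead. The phase depends only on $y$, so it costs nothing, and $\|E_s\|_*\le C\delta^{-d/2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:count}]
By \eqref{eq:mob}, the series $Z(s)$ of Corollary \ref{cor:cont} is
\[
Z(s)=\sum_w\int_{D_w}A_p(z)A_q(g_wz)\,e^{-s(t(q_w,y)-t(\hat p,y))}\,d\lambda .
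\]
This is the Laplace transform of a positive measure $\nu$. The part of $\nu$ coming from $w$ is supported within $C\delta$ of $\ell_w$. The area element of a sphere of radius $\ell$ is $\sinh^d\ell$, so this part has mass $(1+O(\delta))\sinh^{-d}\ell_w$ if $w$ is good. It has at most that mass if $w$ is bad, and no mass otherwise. Also $\int A_p\,d\lambda=\Theta_p+O(\delta)$, and likewise for $q$.

To locate the poles, take $\psi\in C_c^\infty(\R)$. Push the measure $A_p(z)\psi(t-t(\hat p,y))\,d\lambda\,dt$ to $T^1X$ by following the flow. By Lemma \ref{lem:cross} it has a bounded density $f_1$. Define $f_2$ in the same way from $A_q$. For large times, $C_{f_1,f_2}$ is the convolution of $\nu$ with $\psi(t)$ and $\psi(-t)$. Since $\psi$ is arbitrary, \eqref{eq:atoms} shows that the only pole of $Z$ with $\sigma\ge0$ is a simple pole at $0$. Its residue is $\Theta_p\Theta_q/\Vol(T^1X)+O(\delta)$.

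Let $M(L)$ be the convolution of $\int_0^L2^{-d}e^{dt}\,d\nu(t)$ with a smooth probability density $\psi_\delta$ of width $\delta$, obtained by scaling a fixed one. Writing $\widehat\psi_\delta$ for its Laplace transform,
\[
M(L)=\frac{2^{-d}}{2\pi i}\int_{\sigma=1}Z(s)\,\widehat\psi_\delta(d+s)\,\frac{e^{(d+s)L}}{d+s}\,ds .
\]
Move the contour to a line $\sigma=-\beta_1$ avoiding the finite set of Corollary \ref{cor:cont}, with $\beta_1$ close to $1/2$. The factor $\widehat\psi_\delta$ decays rapidly in $\delta|\tau|$. By Lemma \ref{lem:norm},
\begin{equation}\label{eq:M}
M(L)=Q^\delta(L)+O\bigl(\delta^{-d}\log(1/\delta)\,e^{(d-\beta_1)L}\bigr).
\end{equation}
Here $Q^\delta$ lies in a fixed finite-dimensional, translation-invariant space $\mathcal V$ of exponential polynomials. Its only term with exponent of real part at least $d$ is the main term of the theorem, multiplied by $1+O(\delta)$.

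For a large integer $j$, take $\delta_j=e^{-j/(2n)}$ and $L\in[j,j+2]$. Fix $\gamma>d-\frac1{2n}$. The errors in \eqref{eq:M} and Lemma \ref{lem:bad} are $O(e^{\gamma j})$, provided that $\eps$ and $\frac12-\beta_1$ are small. By Lemma \ref{lem:tube}, $M(L)=O(e^{(d+\eps)L})$. The same bound therefore holds for $Q^{\delta_j}$ near this interval, and for its derivative, since all norms on $\mathcal V$ are equivalent. A good word contributes $1+O(\delta+e^{-2\ell_w})$ to $M$. Comparing $N_{p,q}(L)$ with $M(L\pm C\delta_j)$, we obtain
\[
N_{p,q}(L)=Q^{\delta_j}(L)+O(e^{\gamma j}),\qquad L\in[j,j+2].
\]
It remains to remove the dependence on $j$. The difference $Q^{\delta_{j+1}}-Q^{\delta_j}$ is $O(e^{\gamma j})$ on $[j+1,j+2]$. We may assume that $\gamma$ is not the real part of an exponent of $\mathcal V$. Split $\mathcal V$ into the parts with exponents of real part below and above $\gamma$, and choose $\gamma_-<\gamma<\gamma_+$ close to $\gamma$. The lower component of the difference is $O(e^{\gamma j}e^{\gamma_-(L-j)})$ for $L\ge j$. The upper component is $O(e^{\gamma j}e^{-\gamma_+(j-L)})$ for $L\le j$. Summing geometric series, the upper components of $Q^{\delta_j}$ converge to some $Q\in\mathcal V$, and $N_{p,q}(L)=Q(L)+O(e^{\gamma L})$.
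\end{proof}

\section{Cylinders: multipliers and complexity}\label{sec:cyl}

\subsection{Cylinders are multipliers}

\begin{lemma}\label{lem:half}
Multiplication by $\1_{\{\varphi_R>0\}}$ is bounded on $H$, uniformly over all ridges $R\subset\Hy^n$.
\end{lemma}
\begin{proof}
By (S1), it is enough to treat one position of the plane spanned by $R$. Suppose first that $n\ge3$. Use the upper half-space model, with this plane lying over $\{x_1=x_2=0\}\subset\R^d$. Let $(r,\psi)$ be polar coordinates in $(x_1,x_2)$. Up to orientation, the multiplier is $\1_{\{\sin(\psi_y-\psi_x)>0\}}$.

The angular Fourier modes are orthogonal in $\dot H^m$. For $f$ independent of $\psi$, put
\[
N_j(f)=\|fe^{ij\psi}\|^2_{\dot H^m},\qquad N'(f)=\|r^{-m}f\|_2^2 .
\]
We claim that, uniformly in $j\in\Z$,
\begin{equation}\label{eq:modes}
N_j\asymp N_0+|j|^{2m}N',\qquad N'\le CN_0 .
\end{equation}
The second inequality is Hardy's inequality in the variable $x_1$. For the first, note that
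\[
|e^{ij\psi(x)}-e^{ij\psi(x')}|\le2\min\bigl(1,\ |j|\,|x-x'|/r(x')\bigr).
\]
The double integral formula for the norm then gives $|\sqrt{N_j}-\sqrt{N_0}|\le C|j|^m\sqrt{N'}$. On the $j$-th mode we have $\||j|r^{-1}u\|_2\le\|\nabla u\|_2$, and interpolation with $L^2$ gives $|j|^{2m}N'\le CN_j$. These two estimates prove the claim.

Apply the spectral theorem to the bounded form $N'$ on the Hilbert space defined by $N_0$, and use duality in the variable $x$. By \eqref{eq:modes}, up to an equivalent norm, $H$ is a direct integral of weighted spaces $\ell^2(\Z^2)$ with weights
\begin{equation}\label{eq:weight}
\frac{1+b|l|^{2m}}{1+a|j|^{2m}},\qquad 0\le a,b\le C .
\end{equation}
Here $j$ and $l$ are the angular frequencies in $x$ and $y$. For $n=2$, put $R$ at the centre of the disc. The multiplier has the same form, and $H$ is such a space with $a=b=1$.

The multiplier acts on each $\ell^2(\Z^2)$ by convolution along the lines $j+l=\mathrm{const}$. The kernel is $\frac12$ at $0$ and $(1-(-1)^e)/(2\pi ie)$ at $e\ne0$. So it is a combination of the identity, the discrete Hilbert transform, and a modulation of the latter.

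On such a line, the weight \eqref{eq:weight} is $\omega_1/\omega_2$, where each $\omega_i$ is a translate of $(1+a|j|^{2m})^{-1}$ for some bounded $a$. As $2m<1$, the mean of $\omega_i$ on any interval is at most $C$ times its minimum there. Hence the product of the means of $\omega_1/\omega_2$ and $\omega_2/\omega_1$ on any interval is bounded. This is the $A_2$ condition. By the theorem of Hunt, Muckenhoupt and Wheeden \cite{HMW}, it implies that the discrete Hilbert transform is bounded on the weighted space, with a bound depending only on the $A_2$ constant.
\end{proof}

Applying Lemma \ref{lem:half} once for each ridge would lose a factor $C^k$. We avoid this with an inclusion--exclusion formula of bounded depth, of the kind studied by Naiman and Wynn \cite{NW}.

\begin{proof}[Proof of Proposition \ref{prop:mult}]
Let $\varphi_1,\dots,\varphi_N$, with $N\le nk$, be the forms in (P1). Normalize them to equal $1$ at some point of $D_w$. Their convex hull $Q\subset V^*$ is a polytope of dimension less than $D$. Triangulate it using only its vertices.

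Let $z$ be a geodesic at which no $\varphi_i$ vanishes. The convex set $\{\varphi\in Q:\varphi(z)<0\}$ is empty if and only if $z\in D_w$. It deformation retracts onto the subcomplex spanned by the vertices it contains. That subcomplex therefore has Euler characteristic $1-\1_{D_w}(z)$. So almost everywhere
\[
\1_{D_w}=\sum_{S}(-1)^{|S|}\prod_{\varphi\in S}\1_{\{\varphi<0\}},
\]
where $S$ runs over the vertex sets of the simplices, including the empty set. There are at most $(N+1)^D$ terms, each with at most $D$ factors. Lemma \ref{lem:half} gives the bound on $H$, and duality gives it on $H^*$. Finally, $g_wD_w$ is the cylinder of the reversed word with $x$ and $y$ exchanged.
\end{proof}

\subsection{The complexity is subexponential}
We use an entropy argument, in the spirit of the zero entropy theorems of Katok \cite{Ka} for Euclidean polygons and of Buzzi \cite{Bu} for piecewise isometries.

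Let $\mathcal A$ be the set of letters. On $\mathcal A^\Z\times\Sp\times\Sp$, let $S$ be the homeomorphism that shifts the sequence $\omega$ and replaces $z$ by $g_{\omega_0}z$. Write $z_j$ for the geodesic component of $S^j(\omega,z)$. Let $\Omega$ be the compact invariant set on which every block $w=\omega_j\cdots\omega_{j+k-1}$ is a word and satisfies $z_j\in\overline{D_w}$.

\begin{lemma}\label{lem:det}
For every invariant probability measure on $\Omega$, the letter $\omega_0$ is almost surely a function of $(\omega_{<0},z)$.
\end{lemma}
\begin{proof}
For $z=(x,y)$, let $E$ be the orthogonal complement of $\hat x$ and $\hat y$ in $\R^{n,1}$. Then $V=V_1\oplus V_2\oplus V_3$, where
\[
V_1=\hat x\wedge E,\qquad V_2=\R\,\hat x\wedge\hat y\oplus\textstyle\bigwedge^2E,\qquad V_3=\hat y\wedge E .
\]
Give these spaces their natural Euclidean norms, with $\hat x\wedge\hat y/\langle\hat x,\hat y\rangle$ of length one, and make them mutually orthogonal. An isometry $g$ maps the splitting at $z$ to the splitting at $gz$. It acts on the three summands by similarities, of ratios $1/g'(x)$, $1$ and $1/g'(y)$. By \eqref{eq:hyp}, these ratios separate exponentially along forward orbits in $\Omega$. Call a subspace \emph{graded} if it is the sum of its intersections with the $V_j$.

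Unfold the whole chain of $\omega$ around the simplex at time $0$. Let $\Phi\subset V^*$ be the set of all forms that (P1) attaches to its facets, and let $\Phi^-\subset\Phi$ be those coming from $\omega_{<0}$. Any finite subset of $\Phi$ is positive at some point of $V$.

Suppose we are given an equivariant graded subspace $W\subsetneq V$ that is a measurable function of $(\omega_{<0},z)$. Define closed convex cones
\[
K=\{v\in W^\perp:\ \varphi(v)\ge0\text{ for all }\varphi\in\Phi\text{ vanishing on }W\},
\]
and $K^-\supset K$ in the same way from $\Phi^-$. Then $K$ is equivariant, and $K\ne0$ by compactness of the unit sphere of $W^\perp$. We make two observations.

First, $K\cap V_j\ne0$ for some $j$, almost surely. Indeed, the direction of any nonzero vector approaches $V_1\cup V_2\cup V_3$ under forward iteration. So the distance from the unit vectors of $K$ to this union tends to zero along every orbit. By invariance of the measure, it is zero almost everywhere.

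Second, $K^-\cap V_j=K\cap V_j$ for each $j$, almost surely. Indeed $K^-(S(\omega,z))\subset g_{\omega_0}K^-(\omega,z)$, and $g_{\omega_0}$ is a similarity on $V_j$. So the mean distance from the unit sphere of $V_j$ to $K^-\cap V_j$ cannot decrease along orbits. By invariance it is almost surely constant along them, and thus $K^-\cap V_j$ is equivariant. Hence this cone also satisfies all the inequalities imposed at later times.

It follows that $K'=\sum_j(K\cap V_j)$ is a nonzero subcone of $K$ that is a function of $(\omega_{<0},z)$. The subspace $W\oplus\operatorname{span}K'$ has the same properties as $W$ and is larger. Starting from $0$, we obtain a flag $0=W_0\subset W_1\subset\dots\subset W_r=V$ with cones $K_0',\dots,K'_{r-1}$, all determined by $(\omega_{<0},z)$.

Call a nonzero form \emph{positive} if it is nonnegative on $K_j'$, where $j$ is the last index such that the form vanishes on $W_j$. Such a form does not vanish on $K_j'$, so $\varphi$ and $-\varphi$ are never both positive. Every element of $\Phi$ is positive by construction. By (P2), at most one facet of the current simplex has only positive forms. That facet is $\omega_0$.
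\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:complex}]
By compactness and reversal of words, it is enough to show that a point lies in at most $e^{o(k)}$ of the sets $\overline{D_w}$ with $w$ of length $k$, uniformly in the point. Suppose instead that for infinitely many $k$ some $z^{(k)}$ lies in at least $e^{bk}$ of them, where $b>0$.

Choose one of these words uniformly at random, and extend it to a sequence $\omega$ in which it occupies the places $0,\dots,k-1$. Let $\mu_k$ be the law of $S^j(\omega,z^{(k)})$, with $j$ uniform in $\{0,\dots,k-1\}$. A subsequence converges weakly to an invariant measure $\mu$ on $\Omega$.

Let $\xi$ be a finite partition of $\Sp\times\Sp$ with $\mu$-null boundary, and let $M\ge1$. The geodesic $z_j$ is determined by $\omega_0,\dots,\omega_{j-1}$. The chain rule for entropy therefore gives
\[
bk\le M\log|\mathcal A|+\sum_{j=M}^{k-1}\mathrm H\bigl(\omega_j\mid\omega_{j-M},\dots,\omega_{j-1},\xi(z_j)\bigr).
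\]
Conditional entropy is concave in the measure. Letting $k\to\infty$, we get
\[
\mathrm H_\mu(\omega_0\mid\omega_{-M},\dots,\omega_{-1},\xi(z))\ge b .
\]
Now let $M\to\infty$ and refine $\xi$. This gives $\mathrm H_\mu(\omega_0\mid\omega_{<0},z)\ge b$, contradicting Lemma \ref{lem:det}.
\end{proof}

\section{Ergodicity and weak mixing}\label{sec:erg}

We begin with Hopf's argument. The usual local ergodicity theorem for systems with singularities (see \cite{LW}) is replaced by two facts about a function $U$ of bounded variation on an open subset of $\R^{2d}$ \cite[Lemma 3.76 and Theorem 3.77]{AFP}. The measure $DU$ vanishes on sets of zero $(2d-1)$-dimensional measure. On a $C^1$ hypersurface, it equals the jump of $U$ times the unit normal times surface measure.

\begin{proof}[Proof of Proposition \ref{prop:wm}]
The function $|u|$ is invariant, so by truncation we may assume that $u$ is bounded. Write $u=e^{i\tau t}U(x,y)$ over each simplex, and put $U^*=|x-y|^{-2i\tau}U$. By \eqref{eq:mob}, almost everywhere on $D_w$,
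\begin{equation}\label{eq:eig}
U(g_wz)=g_w'(y)^{i\tau}U(z),\qquad U^*(g_wz)=g_w'(x)^{-i\tau}U^*(z).
\end{equation}

\emph{Bounded variation.} Work in a small coordinate patch of $G_i$. For a unit vector $e$ and small $\eps>0$, put $z^\eps=(x+\eps e,y)$. If $z$ and $z^\eps$ have the same first $k$ letters, then $T^kz$ and $T^kz^\eps$ are within $C\eps e^{-ck}$ of each other, by \eqref{eq:mob} and \eqref{eq:hyp}. If their next letters differ, then by (P2) $T^kz$ is within that distance of one of finitely many algebraic hypersurfaces $\{\varphi_R=0\}$. As $T$ preserves $\lambda$, this happens on a set of measure at most $C\eps e^{-ck}$.

On the set where all future letters agree, \eqref{eq:eig} gives
\[
|U(z)-U(z^\eps)|=|U(T^kz)-U(T^kz^\eps)|.
\]
Approximate $U$ in $L^1$ by a uniformly continuous function and let $k\to\infty$. The integral of the right side over this set tends to zero. So $U(z)=U(z^\eps)$ almost everywhere on it. Hence $\int|U(z^\eps)-U(z)|\le C\eps$, and $D_xU$ is a finite measure.

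Let $\Sigma_k$ be the union of the boundaries of the cylinders of length $k$. On a compact set disjoint from $\Sigma_k$, the first $k$ letters agree for small $\eps$. So the complement of $\Sigma_k$ has $|D_xU|$-measure at most $Ce^{-ck}$. By (P3), $D_xU$ is therefore concentrated on the set $\Sigma^+$ of geodesics that meet an unfolded ridge at or after their exit from $\Delta_i$.

By symmetry, $D_yU^*$ is a finite measure concentrated on the set $\Sigma^-$ of geodesics that meet an unfolded ridge at or before their entry into $\Delta_i$. Thus $U$ has bounded variation, and the singular part of $D_yU$ is concentrated on $\Sigma^-$.

\emph{No jumps.} A geodesic in $\Sigma^+\cap\Sigma^-$ joins two distinct points of two ridges. So $\Sigma^+\cap\Sigma^-$ is a countable union of sets of dimension at most $2(n-2)=2d-2$, and we may ignore it. For the same reason we may ignore geodesics contained in the plane of a ridge.

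If a geodesic $z$ meets $R$ and does not lie in its plane, then $y\mapsto\varphi_R(x,y)$ has nonzero differential at $z$. Indeed, its zero set is the boundary of the hyperplane through $R$ and $x$. So the rest of $\Sigma^+$ is covered by countably many smooth hypersurfaces whose normals have nonzero $y$-component. On $\Sigma^+\setminus\Sigma^-$ the measure $D_yU$ vanishes, and therefore the jump of $U$ vanishes there. It follows that $D_xU=0$. Symmetrically, $D_yU^*=0$.

\emph{Conclusion.} Locally, $U$ depends only on $y$ and $U^*$ only on $x$. So $|U|$ is locally constant. Where it is nonzero, $|x-y|^{2i\tau}$ is a product of a function of $x$ and a function of $y$. Since the mixed Hessian of $\log|x-y|$ is nonzero, this forces $\tau=0$, and then $U=U^*$ is locally constant. Each $G_i$ is connected, so $U$ is constant on it. By \eqref{eq:eig}, the constants of adjacent simplices agree. As $X$ is connected, $u$ is constant.
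\end{proof}

\end{document}
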